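\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbf C}}
\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\QQ}{{\mathbf Q}}
\newcommand{\OO}{{\mathscr O}}
\newcommand{\NN}{{\mathscr N}}
\newcommand{\HH}{{\mathrm H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cP}{{\mathcal P}}

\begin{document}

\title{Rigid curves with prescribed moduli on quintic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a subvariety of $M_g$ of codimension at most $101$ contains, for every sufficiently large $d$, the class of a smooth infinitesimally rigid curve of degree $d$ on a smooth quintic threefold. The bound $101$ is optimal. In particular, every curve of genus at most $34$ is a rigid curve on a smooth quintic, and this fails in each higher genus.
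\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Rigid curves and their moduli}

A smooth connected curve $C$ on a complex Calabi-Yau threefold $X$ is \emph{infinitesimally rigid} if $\HH^0(\NN_{C/X})=0$. Since $\chi(\NN_{C/X})=0$, such a curve extends uniquely to all small deformations of $X$. This gives a germ of a map from the deformation space of $X$ to the moduli space of curves, which we call the \emph{moduli map} of $C\subset X$.

On the general quintic, infinitesimally rigid rational curves were found by Clemens \cite{Cl83} and, in every degree, by Katz \cite{Ka86}. Knutsen \cite{Kn12} treated all genera $g\le22$ in large degree, and Yu \cite{Yu12} added some cases up to genus $29$. Zahariuc \cite[Theorem 1.1]{Za18} removed the restriction on the genus: for $d\gg_g0$, the space of degree $d$, genus $g$ stable maps to a general quintic has an isolated point with smooth source. Ran \cite{Ra22} later constructed infinitesimally rigid curves of every genus and all high degrees.

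These theorems do not say which abstract curves occur. There is one evident constraint. Quintics have $101$ moduli, so the isolated genus $g$ curves on smooth quintics form a countable union of constructible subsets of $M_g$ of dimension at most $101$. If $\dim M_g\ge102$, that is, if $g\ge35$, a very general linear section of $M_g$ of codimension $102$ misses all of them. Our main result is that no subvariety of smaller codimension can do so.

\begin{thm}\label{main}
Let $g\ge0$ and let $Z\subset M_g$ be an irreducible locally closed subvariety of codimension at most $101$. For every $d\gg_Z0$, there exist a smooth quintic threefold $X$ and a smooth, infinitesimally rigid curve $C\subset X$ of genus $g$ and degree $d$ such that $[C]\in Z$.

Moreover, we may require that the moduli map be transverse to $Z$, and that $(X,[C])$ lie in a given dense open subset of $|\OO_{\PP^4}(5)|\times Z$. The bound on $d$ then depends on this subset too.
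\end{thm}

Here $M_0$ is a point and $M_1$ is the $j$-line. Differentials are computed on the moduli stack ${\mathcal M}_g$, which for $g=1$ means ${\mathcal M}_{1,1}$, via the Jacobian. The case $Z=M_g$ contains the theorem of \cite{Za18}. Taking $Z$ as small as possible, and recalling the dimension count above, we get the following.

\begin{corollary}
$(a)$ Every smooth projective curve of genus at most $34$ embeds, in every sufficiently large degree, as an infinitesimally rigid curve in a smooth quintic threefold. A very general curve of genus at least $35$ is not an isolated curve on any smooth quintic threefold.

$(b)$ For all $g\ge0$ and $d\gg_g0$, the general quintic threefold contains a smooth, infinitesimally rigid curve of genus $g$ and degree $d$ whose moduli map has the largest possible rank, $\min(101,\dim M_g)$.
\end{corollary}

The corollary is a threefold counterpart of the theorem of Mori and Mukai that the general curve of genus $g$ lies on a K3 surface exactly when $g\le9$ or $g=11$ \cite{MM83,Mu88}; see \cite{Ke15,CFGK17} for singular curves on K3 surfaces. We do not obtain a degree bound which is uniform in $Z$, and we cannot prescribe $X$ beyond the open condition in the theorem.

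\subsection{The approach by specialization}

As in \cite{Za18,Ra22}, we degenerate the quintic to a threefold with two components. Ours are a cubic and a quadric, meeting along a surface $S$. The cubic is rationally connected, so it contains every curve (compare \cite{Sa10}). To turn a curve $C$ on the cubic into a limit of curves on quintics, we must attach a rational curve in the quadric, a \emph{cap}, at each point where $C$ crosses $S$ away from the base locus of the degeneration.

Our caps are sections of rational elliptic surfaces, an echo of the infinitely many rational curves on a K3 surface used in \cite{Cl83}. They are indexed by a lattice vector $a$. We arrange that $S$ cut a \emph{cuspidal} fiber on each elliptic surface. The position of a cap on $S$ is then linear in $a$, and its first order behavior under all deformations of the quintic is rational in $a$. Section 2 proves this.

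\subsection{Complex caps and integral caps}

Rationality allows us to give $a$ complex values, so that any curve can be capped formally. In section 3 we show that the formal moduli map of a suitable embedding of a given curve is transverse to $Z$. The tool is the attaching and smoothing of rational curves, as in \cite{Ko96,GHS03}.

We then regard the complex vectors $a$ as $p$-adic vectors and approximate them by integral ones. This produces an actual degenerate curve whose moduli point is $p$-adically close to $Z$. Hensel's lemma moves it onto $Z$, and by choosing the approximation error we force this correction to smooth the quintic. The idea of lifting rigid configurations from characteristic $p$ is borrowed from the work on K3 surfaces in \cite{BHT11,LL12}.

\section{Description of the degeneration and of the caps}

\subsection{A pencil of plane cubics}

Let $c=x_3^2x_4-x_2^3$ and $E=\{c=0\}\subset\PP^2$. The function $u=x_2/x_3$ identifies the smooth locus of $E$ with the additive group. Let $b_1,\dots,b_9\in E$ be the points with coordinates
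$$(u_1,\dots,u_9)=(1,2,\dots,8,-36).$$
These numbers have sum zero, so the $b_j$ are cut out on $E$ by a cubic form $K$. No three have sum zero, so no member of the pencil $\langle c,K\rangle$ contains a line. Let $\Sigma$ be the blowup of $\PP^2$ at the $b_j$, with exceptional curves $e_j$. Then $\zeta=K/c:\Sigma\to\PP^1$ is an elliptic fibration with integral fibers, and $E$ is the fiber at infinity. The Euler numbers of $\Sigma$ and $E$ are $12$ and $2$, so some other fiber has a singular point $o$. No section passes through $o$. In particular, $o$ is a point of $\PP^2\setminus E$.

Set
$$\cA=\Big\{a\in\CC^9:\sum a_j=1\Big\},\qquad u(a)=\sum a_ju_j,\qquad \deg a=\frac32\Big(\sum a_j^2-1\Big).$$
For integral $a\in\cA$, let $P_a$ be the section which is linearly equivalent to $\sum a_je_j$ on the generic fiber. From $P_a^2=-1$ we find
\begin{equation}\label{class}
P_a\sim\sum a_je_j+\tfrac13(\deg a)E .
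\end{equation}
Thus $P_a$ has degree $\deg a\in3\ZZ$ in the plane, and it meets $E$ at the point $u(a)$.

\begin{lemma}\label{sigma}
$(a)$ For each $N$, the $N$-jet of the section $P_a$ at $\zeta=\infty$ is given by a regular function of $a\in\cA$.

$(b)$ For each $j$ and each $r\ge0$, the sum $\sum_{y\in P_a\cap e_j}\zeta(y)^r$, counted with intersection multiplicities, is given by a regular function on $\{a\in\cA:u(a)\ne u_j\}$.
\end{lemma}

\begin{proof}
The argument imitates the construction of $p$-adic heights from the sigma function \cite{MT91}. Take $e_j$ as zero section and put $s=1/\zeta$. As its fibers are integral, $\Sigma$ is a Weierstrass fibration, whose coefficients $g_2,g_3$ near $s=0$ are divisible by $s$. The coefficients of the Weierstrass series $\sigma(\vartheta)$ and $\wp(\vartheta)-\vartheta^{-2}$ are weighted homogeneous polynomials in $g_2,g_3$ of increasing weights. Both series are therefore polynomials modulo $s^N$, and $\sigma(\vartheta)/\vartheta\equiv1$ modulo $s$.

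By the addition theorem, $(\wp,\wp')$ is a homomorphism from ${\mathbb G}_a$ to the smooth locus of the fibration over $\CC[s]/s^N$. It is an isomorphism, because it is one at $s=0$. Hence sections have an injective, additive logarithm $\vartheta(P)\in\CC[[s]]$. We have $\vartheta(P_a)=\sum a_i\vartheta(e_i)$, which proves $(a)$. The constant term of $\vartheta(P_a)$ is a nonzero multiple of $u(a)-u_j$.

For a section $P\ne0$, let $\delta_P(\zeta)$ be the monic polynomial defining $P\cap e_j$ over the affine line. Let $\mathsf x=\zeta^2\wp$ be the Weierstrass coordinate over this line. On the fiber square of the smooth locus, the function $\mathsf x(P)-\mathsf x(P')$ has simple zeroes along $P=\pm P'$ and double poles along $P=0$ and $P'=0$. Its divisor has no vertical component, since the function is nonconstant on each fiber. So, for sections with $P,P',P\pm P'\ne0$,
$$\mathsf x(P)-\mathsf x(P')=\mathrm{const}\cdot\frac{\delta_{P+P'}\,\delta_{P-P'}}{\delta_P^2\,\delta_{P'}^2}.$$
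Compare this with the classical identity
$$\wp(\vartheta)-\wp(\vartheta')=-\frac{\sigma(\vartheta+\vartheta')\,\sigma(\vartheta-\vartheta')}{\sigma(\vartheta)^2\,\sigma(\vartheta')^2}.$$
We see that $\Theta(P)=d\log\big(\zeta\,\delta_P/\sigma(\vartheta(P))\big)\in\CC((s))\,ds$ satisfies the parallelogram law for all such pairs. Second differences of $n\mapsto\Theta(nP)$ for large $n$, taken with steps $1$ and $2$, give $\Theta(2P)=4\Theta(P)$. As $\Theta$ is even, the law holds for all pairs once we set $\Theta(0)=0$. So $\Theta$ is a quadratic form, and $\Theta(P_a)$ is a polynomial in $a$. The sums in $(b)$ are the coefficients of
$$d\log\delta_{P_a}=\Theta(P_a)+d\log\sigma(\vartheta(P_a))-d\log\zeta,$$
and these are polynomials in $a$ and $(u(a)-u_j)^{-1}$.
\end{proof}

We will need a polynomial map $(u,\nu)\mapsto a(u,\nu)\in\cA$ such that
\begin{equation}\label{standard}
u(a(u,\nu))=u,\qquad\deg a(u,\nu)=\nu,\qquad a_8=a_9=0.
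\end{equation}
To obtain one, take $a=(2-u,u-1,n,0,0,0)$, where $n=\alpha(1,-1,-1,1)+\alpha'(1,-3,3,-1)$ and $\alpha+\sqrt{-5}\,\alpha'=1$. On this line $\sum n_j^2=4\alpha^2+20\alpha'^2$ is an affine coordinate, so the equation $\deg a=\nu$ determines $n$ as a polynomial in $u$ and $\nu$.

\subsection{The union of a cubic and a quadric}\label{family}

Use coordinates $x_0,\dots,x_4$ on $\PP^4$, and let $\rho$ be the projection to the plane above. Let $\ell,\ell'$ be general linear forms in $x_2,x_3,x_4$ vanishing at $o$. Let $m$ and $H$ be general forms on $\PP^4$ of degrees $1$ and $2$. Put
$$Q_0=x_0x_1-\ell\ell',\qquad G_0=c+mQ_0,\qquad F_0=KH,$$
$$S=\{G_0=Q_0=0\}=\{c=Q_0=0\},\qquad B=S\cap\{F_0=0\}.$$
The quadric $Q_0=0$ contains the planes
$$\Pi_\lambda=\{x_0=\lambda\ell,\ \lambda x_1=\ell'\},\qquad\lambda\in{\mathbb G}_m .$$
Each projects isomorphically to $\PP^2$, and two of them meet only at the vertex, which lies over $o$. In this way $(\PP^2\setminus o)\times{\mathbb G}_m$ is an open subset of the quadric.

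The surface $S$ is integral, with birational coordinates $(u,\lambda)$. The curve $B$ is generically smooth: it consists of the nine conics over the $b_j$ and a general quadric section of $S$. Let $S^\circ\subset S$ be the dense open set of points $(u,\lambda)$ at which $x_3\ell\ell'F_0\neq0$ and for which $H$ vanishes at none of the nine points $b_j\in\Pi_\lambda$.

\begin{lemma}\label{cubic}
The cubic $G_0=0$ has isolated singularities and is not a cone.
\end{lemma}

\begin{proof}
By Bertini's theorem the singular points lie on $S$, where $dG_0=dc+m\,dQ_0$. At the points of $S$ with $x_0=x_1=0$, the forms $dc$ and $dQ_0$ are independent. At any other singular point we must have $m=0$ and $dc=0$. This leaves the two points $x_2=x_3=Q_0=m=0$. There the quadratic term $x_4x_3^2+dm\,dQ_0$ is nonzero, as $dm$ and $dQ_0$ are independent.
\end{proof}

Let $\cP$ be the affine space of quadruples $\pi=(t,G,Q,F)$, where $t$ is a scalar and $G,Q,F$ are forms of degrees $3,2,5$. Let $\pi_0=(0,G_0,Q_0,F_0)$. Its tangent space $T$ has dimension $1+35+15+126=177$, and we write $v=(\dot t,\dot G,\dot Q,\dot F)$ for elements of $T$. We consider the family of quintics
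$${\mathcal X}=\{GQ+tF=0\}\subset\PP^4\times\cP .$$
Along $t=G=Q=F=0$ it is locally the product of a threefold node with a smooth variety. Let $W^1$ and $W^2$ be the small resolutions obtained by blowing up $(t,G)$ and $(t,Q)$. They contain the respective charts
\begin{equation}\label{charts}
\{G=t\eta,\ \eta Q+F=0\},\qquad\{Q=t\eta,\ \eta G+F=0\},
\end{equation}
where $\eta$ is a fiber coordinate on $\OO(3)$, respectively $\OO(2)$. Let $W$ be the scheme obtained by gluing $W^1$ and $W^2$ along the smooth locus of ${\mathcal X}$. It is not separated, but it agrees with ${\mathcal X}$ over $t\ne0$, and we only use it as a target for infinitesimal deformations of curves.

The fiber of $W^1$ over $\pi_0$ contains the blowup of the cubic along $B$. Remove from this blowup the fibers over the finitely many singular points of the cubic and of $B$, and call the resulting smooth threefold $Y_1$. The fiber of $W^2$ contains the blowup $Y_2$ of the quadric along $B$. We keep the name $S$ for the proper transforms of $S$. By adjunction, $Y_1$ carries a nowhere vanishing $3$-form $\Omega$ with a simple pole along $S$ and no other pole. The map $W\to\cP$ is smooth at the smooth points of $Y_i\setminus S$.

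Near $S^\circ$, the functions
$$z=Q/x_3^2,\qquad w=-x_3^2G/F,\qquad u=x_2/x_3,\qquad\lambda=x_0/\ell,$$
together with the coefficients of $G,Q,F$, are \'etale coordinates on $W$. We have $t=zw$, and in the central fiber $Y_1=\{w=0\}$ and $Y_2=\{z=0\}$.

\subsection{Caps and their first order deformations}\label{caps}

Let $a\in\cA$ be integral and suppose that $q=(u(a),\lambda)\in S^\circ$. The \emph{cap} $R_{a,\lambda}\subset Y_2$ is the copy of $P_a$ lying over $\Pi_\lambda$. By the definition of $S^\circ$, a neighborhood of it in $Y_2$ is isomorphic to a neighborhood of $P_a\times\{\lambda\}$ in $\Sigma\times{\mathbb G}_m$. So the cap is a smooth rational curve of degree $\deg a$ which meets $S$ only at $q$, transversally. Its normal bundle is $\OO(-1)\oplus\OO$, with the second summand spanned by $\partial_\lambda$.

Let $C\subset Y_1$ be a germ of a curve through $q$, transverse to $S$. Its \emph{slope} is $A=d(u,\lambda)/dz\in\CC^2$, evaluated at $q$. Dots will denote first order variations.

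\begin{proposition}\label{boundary}
There are regular functions $\beta$ and $\psi$ on
$$\{(a,\lambda,A)\in\cA\times{\mathbb G}_m\times\CC^2:(u(a),\lambda)\in S^\circ\},$$
with values in $\CC$ and $T^\vee$, which have the following property. If $a$ is integral, then for any first order deformation of $C\cup R_{a,\lambda}\to W$ over $v\in T$, the variation along $C\setminus q$ at constant $z$ satisfies
\begin{equation}\label{bc}
\dot u=\dot t\,\beta/z+\psi(v)+O(z),\qquad\dot\lambda=O(1).
\end{equation}
\end{proposition}

\begin{proof}
Write $R=R_{a,\lambda}$ and let $\beta$ be the value of $du/dw$ along $R$ at $q$. It is regular in $(a,\lambda)$ by Lemma \ref{sigma}$(a)$. Near $q$ the deformed curve is a graph over $zw=\epsilon\dot t$, where $\epsilon^2=0$. Substituting $w=\epsilon\dot t/z$ on one branch and $z=\epsilon\dot t/w$ on the other gives
\begin{align*}
(\dot u,\dot\lambda)&=\dot t\,(\beta,0)/z+(\dot u_0,\dot\lambda_0)+O(z)&&\text{on }C,\\
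(\dot u,\dot\lambda)&=\dot t\,A/w+(\dot u_0,\dot\lambda_0)+O(w)&&\text{on }R,
\end{align*}
with the same constant terms. It remains to compute $\dot u_0$.

Dehomogenize by $x_3=1$. The $2$-form $du\wedge dc/c$ is regular on $\PP^2\setminus E$. Contracting it with the variation of $\rho|_R$, we obtain a rational $1$-form
$$\gamma=(\dot u\,dc-\dot c\,du)/c$$
on $R$, independent of local trivializations of the deformed curve. Its poles lie at $q$ and on the $e_j$.

Near $q$, regard $c$ as a function of the coordinates on $W$. On $Y_2$ it is $w$ times a unit, and along $R$ we have $\dot z=\dot t/w$. Hence the polar part of $\dot c/c$ does not involve $\dot u_0$ or $\dot\lambda_0$. It follows that $\mathrm{Res}_q\gamma-\dot u_0$ is a linear form in $v$ whose coefficients are regular functions of $A$ and of a finite jet of $R$ at $q$.

Near a point $y\in R\cap e_j$, use the second chart in \eqref{charts}. On the deformed curve we have $Q_0=\epsilon(\dot t\eta-\dot Q)$, and therefore
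$$\eta c+KH+\epsilon r=0,\qquad r=\dot t\,m\eta^2+(\dot G-m\dot Q)\eta+\dot F.$$
With $\zeta=-\eta/H$, this reads $K=\zeta c-\epsilon r/H$. Write $du\wedge dc=k_j\,dK\wedge dc$ near $b_j$, with $k_j$ a unit. Then
$$\gamma=k_j\,\frac{\dot K\,dc-\dot c\,dK}{c}=k_j(\dot\zeta\,dc-\dot c\,d\zeta)-\frac{k_jr}{H}\,\frac{dc}{c}.$$
So $\mathrm{Res}_y\gamma$ is the intersection multiplicity of $R$ and $e_j$ at $y$, times a polynomial of degree at most $2$ in $\zeta(y)$. The coefficients of this polynomial are values at $b_j\in\Pi_\lambda$; they are linear in $v$, regular in $\lambda$, and independent of $a$ and $y$.

The residue theorem now expresses $\dot u_0$ as a linear form $\psi(v)$, which is regular in $(a,\lambda,A)$ by Lemma \ref{sigma}.
\end{proof}

\section{Rigid curves in the central fiber}

\subsection{Decorated curves}

Condition \eqref{bc} makes sense for all $a\in\cA$, whether or not there is a cap. We use it as a boundary condition for curves in $Y_1$.

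\begin{definition}
A \emph{decorated curve} is an unramified map $f:D\to Y_1$ from a connected projective nodal curve, such that $f^{-1}(S)$ is a reduced finite set of smooth points mapping to $S^\circ$, together with a vector $a_q\in\cA$ satisfying $u(a_q)=u(q)$ for each $q\in f^{-1}(S)$. These points $q$ are the \emph{ends}.

Let $\NN^u_D$ be the subsheaf of the normal bundle of $f$ given by $\dot u=0$ at the ends. We call $D$ \emph{rigid} if $\HH^0(\NN^u_D)=0$.
\end{definition}

Since $K_{Y_1}=-S$, we have $\chi(\NN^u_D)=0$. So a rigid curve also has $\HH^1(\NN^u_D)=0$. Rigidity does not depend on the $a_q$.

A \emph{motion} of $D$ over $v\in T$ is a first order deformation $D_\epsilon$ of $D$ with an extension of $f$ to a map $D_\epsilon\setminus\{\text{ends}\}\to W$ over $\pi_0+\epsilon v$, taken up to isomorphism. We require that at each end the pullback of $z$ be regular and that \eqref{bc} hold. Motions exist locally, and they are the sections of a vector bundle which is an extension of $T\otimes\OO_D$ by $\NN^u_D$. By the regularity of $\beta$ and $\psi$, this bundle exists in families of decorated curves, including families in which nodes are smoothed. Consequently a rigid curve has a unique motion $s_D(v)$ over each $v$, which is linear in $v$ and regular in families.

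All our curves will consist of a smooth curve $C$ with trees of rational curves attached. If $D$ is rigid, contracting the trees in $D_\epsilon$ defines a linear map
$$\kappa_D:T\longrightarrow\HH^1(C,T_C),$$
which is again regular in families.

\begin{rem}\label{contract}
Suppose that a tree is attached at a node which deforms as $zw=\epsilon e$, with $w$ the coordinate on the tree. The contraction is obtained by deleting the tree and using $z$ as a coordinate at the puncture. Indeed, $e/w$ is the polar part of a function on the tree with no other pole, so $z$ extends over the tree after adding $\epsilon$ times a function regular at the node.
\end{rem}

\begin{lemma}\label{integral}
Let $C$ be a smooth rigid decorated curve with all $a_q$ integral, and let $D$ be obtained by attaching the cap $R_{a_q,\lambda(q)}$ at each end $q$. Then the normal bundle of $D$ in the central fiber of $W$ has no cohomology. The resulting deformation of $D$ over the germ $(\cP,\pi_0)$ has moduli map with differential $\kappa_C$.
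\end{lemma}

\begin{proof}
The normal bundle is glued from those of the components along the spaces $T_qS$. On a cap the sections are the multiples of $\partial_\lambda$, and $\HH^1=0$. So its cohomology is that of $\NN^u_C$. By Proposition \ref{boundary}, the deformation over $v$ induces a motion of $C$, which must be $s_C(v)$. Now apply Remark \ref{contract}.
\end{proof}

From here until \S\ref{final}, all decorations have the form $a_q=a(u(q),\nu_q)$ as in \eqref{standard}. When a curve is deformed, the numbers $\nu_q\in\CC$ are kept fixed. The \emph{weight} of $D$ is $\deg f^*\OO(1)+\sum\nu_q$.

\subsection{Attaching rational curves}

Call a map $f:C\to Y_1$ from a smooth curve of genus $g$ \emph{flexible} if $\HH^1(f^*T_{Y_1}(-\mathfrak d))=0$ for some divisor $\mathfrak d$ of degree $g+2$. The vanishing then holds for every divisor of degree at most $2$, because every class of degree at least $g$ is effective. For $g=0$, flexible means very free. We use two standard facts; compare \cite[Chapter II]{Ko96}.

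(F1) On the space of flexible maps from $C$, evaluation at two distinct points and evaluation of $1$-jets are smooth. A general deformation of $f$ is therefore an embedding, is transverse to $S$, and misses any given subset of codimension $2$. It also satisfies:
\begin{equation}\label{planes}
\text{each end $q$ is the only point of $C$ which maps to }\Pi_{\lambda(q)}\subset\PP^4 .
\end{equation}
Indeed, the pairs of points violating this form a subset of codimension $3$ in $Y_1\times Y_1$.

(F2) Let $D$ be obtained from a flexible $C$ by attaching trees of free rational curves. Then $\HH^1(D,f^*T_{Y_1}(-\mathfrak d))=0$, and $D$ is the special fiber of an iterated blowup of the constant family with fiber $C$. So $D\to Y_1$ deforms to a flexible map from the \emph{same} curve $C$. If $D$ is a decorated curve, then $h^0(\NN^u)$ does not increase under a general such smoothing. If $D$ is rigid, then the rank of $\kappa$, followed by any fixed linear map, does not decrease.

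\begin{lemma}\label{lines}
Through a general point of $Y_1$ there pass three free, rigid lines with independent tangent directions.
\end{lemma}

\begin{proof}
By Lemma \ref{cubic}, the lines through a general point lie in the smooth locus of the cubic. They are free, hence have trivial normal bundle. They therefore form a reduced complete intersection of a conic and a cubic in the plane of tangent directions, and these six points are not collinear. As general members of free families, the lines meet $S$ transversally at two points of $S^\circ$. It suffices to show that the non-rigid lines with this last property form a family of dimension at most one.

Let $q_1,q_2\in S^\circ$ span a line which is not on the quadric. The line lies on $c+mQ_0=0$ exactly when $m$ restricts on it to the linear form $-c/Q_0$. This prescribes $m(q_1)$ and $m(q_2)$. The triples $(q_1,q_2,m)$ thus form a smooth irreducible variety of dimension $7$. The line is rigid if the Jacobian of the two equations with respect to $\lambda(q_1),\lambda(q_2)$ is invertible.

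Choose a linear form vanishing on the line but not on $\partial_\lambda$ at $q_1$ or $q_2$. Adding a multiple of it to $m$ preserves the equations and adds the same multiple of an invertible diagonal matrix to the Jacobian. So the determinant is not identically zero, and it vanishes in dimension at most $6$. Since $m$ is general in a space of dimension $5$, the claim follows.
\end{proof}

Let $D$ and $R$ be decorated curves with smooth points mapping to the same $y\in Y_1\setminus S$. Take local coordinates $z,w$ at these points, and assume that the corresponding tangent vectors $\tau_D,\tau_R$ are independent. Gluing gives a decorated curve $D\cup R$. In local coordinates on $W$ centered at $y$, a first order deformation has the form $f_D(z)+f_R(w)+\epsilon\xi(z,w)$ on $zw=\epsilon e$. Hence a motion of $D\cup R$ consists of a number $e$, a motion of $D$ with pole $e\tau_R/z$ at $y$, and a motion of $R$ with pole $e\tau_D/w$, whose constant terms satisfy
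\begin{equation}\label{match}
\Omega(\tau_D,\tau_R,\xi_D-\xi_R)=0 .
\end{equation}
Here a motion with pole $\tau/z$ is one given near $y$ by $f+\epsilon(\tau/z+\xi_D+O(z))$. Its constant term $\xi_D$ is defined modulo $\tau_D$.

\begin{lemma}\label{exist}
For every smooth projective curve $C$ and every prime divisor $\Delta\ne S$ of $Y_1$, there is a flexible, rigid embedding $C\subset Y_1$ which meets $\Delta\setminus S$.
\end{lemma}

\begin{proof}
The preimage in $Y_1$ of a general hyperplane is a blowup of a smooth cubic surface, and it meets $\Delta$. A very free rational curve on this surface through a point of $\Delta$ is very free in $Y_1$, since the surface has normal bundle $\OO(1)$. Composing with a cover $C\to\PP^1$ of degree at least $3g+1$ gives a flexible map. We may deform it so that it meets $\Delta$ properly, a property which persists under further deformation.

Among the flexible decorated embeddings of $C$ meeting $\Delta$ properly, take a general one with $h^0(\NN^u_C)$ minimal. It misses $\Delta\cap S$ by (F1). Suppose that $s\in\HH^0(\NN^u_C)$ is nonzero. By Lemma \ref{lines}, there is a rigid line $R$ through a general $y\in C$ with $\Omega(\tau_C,\tau_R,s(y))\ne0$.

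Consider a motion of $C\cup R$ over $0$, with parameter $e$ and restriction $s'$ to $C$. The $1$-form $\Omega(df,s',s)$ is regular at the ends, because $s$ and $s'$ are both multiples of $\partial_\lambda$ there. Its only residue is $e\,\Omega(\tau_C,\tau_R,s(y))$, so $e=0$. The motion of $R$ then vanishes, and \eqref{match} becomes a nontrivial condition on $s'\in\HH^0(\NN^u_C)$. Thus $h^0$ has dropped, and (F2) contradicts minimality.
\end{proof}

For rigid $D$ and $R$ meeting as above, define $h_{D,R}\in T^\vee$ by
$$h_{D,R}(v)=\Omega\big(\tau_D,\tau_R,s_D(v)(y)-s_R(v)(y)\big).$$
It is the rate at which $v$ separates the two curves. For $\tau\in T_yY_1$, let $\Gamma_y(\tau)$ be the motion of $D$ over $0$ with pole $\tau/z$ at $y$. It exists and is unique because $\NN^u_D$ has no cohomology.

Attaching one rigid curve to $D$ might destroy rigidity. Attaching two at nearby points is a small perturbation, which we can compute.

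\begin{lemma}\label{two}
Let $D,R_1,R_2$ be rigid curves through $y$ with $\Omega_0=\Omega(\tau_D,\tau_1,\tau_2)\neq0$, where $R_2$ is a free rational curve. Let $D_\delta$ be obtained from $D$ by attaching $R_1$ at $y$ and a small deformation of $R_2$ at the point $z=\delta$. Then $D_\delta$ is rigid for small $\delta\ne0$. With $h_i=h_{D,R_i}$, the motion induced by $s_{D_\delta}(v)$ on $D$ is
\begin{equation}\label{perturb}
s_D(v)+\frac{\delta}{\Omega_0}\,\Gamma_y\big(h_2(v)\tau_1+h_1(v)\tau_2\big)+O(\delta^2).
\end{equation}
This expansion applies to its values away from $y$ and to its Kodaira-Spencer class.
\end{lemma}

\begin{proof}
Let $e_1,e_2$ be the parameters of the two nodes. They determine the motions of the three pieces. The motion of $D$ is $s_D(v)+e_1\Gamma_y(\tau_1)+e_2\Gamma_{z=\delta}(\tau_2(\delta))$, and $\Gamma_{z=\delta}(\tau)-\tau/(z-\delta)$ is holomorphic in $(z,\delta)$ near the origin. So the two conditions \eqref{match} read
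\begin{align*}
h_1(v)+O(1)\,e_1+\big(-\Omega_0/\delta+O(1)\big)e_2&=0,\\
h_2(v)+O(\delta)\,v+\big(-\Omega_0/\delta+O(1)\big)e_1+O(1)\,e_2&=0 .
\end{align*}
For small $\delta\neq0$ this system has a unique solution, which proves rigidity. The solution is $(e_1,e_2)=\delta\,\Omega_0^{-1}(h_2(v),h_1(v))+O(\delta^2)$.
\end{proof}

\subsection{Variation of moduli}

A \emph{test curve} is an embedded, very free, rigid decorated rational curve. Let $U\subset Y_1\setminus S$ be the set of points lying on test curves. It is open, and its complement has codimension at least $2$ by Lemma \ref{exist}. At each point of $U$, the general tangent direction is that of a test curve. Let $T^0\subset T$ be the common kernel of all the forms $h_{R,R'}$, where $R$ and $R'$ are test curves meeting with distinct tangents at a point of $U$.

\begin{proposition}\label{visible}
The codimension of $T^0$ in $T$ is at least $101$.
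\end{proposition}

\begin{proof}
Let $v\in T^0$ and $y\in U$. The lifts of $v$ to $T_yW$ form an affine space of dimension $3$. Each test curve $R$ through $y$ determines a line $s_R(v)(y)$ in this space, with direction $\tau_R$. Any two of these lines with distinct directions meet. Three pairwise incident lines with independent directions are concurrent. Since general directions occur, all the lines pass through one point $\xi(y)$. \'Etale locally on $U$ we can choose three test curves through $y$ with independent tangents, depending algebraically on $y$. So $\xi$ is a regular lift of $v$ along $U$.

Use the first chart in \eqref{charts}. Its central fiber is
$$Y^\circ=\{G_0=\eta Q_0+F_0=0\}$$
in the total space of $\OO(3)$. It is Cohen-Macaulay and $Y^\circ\setminus U$ has codimension at least $2$, so $\xi$ extends to $Y^\circ$. Moreover, $Y^\circ$ is the quotient by ${\mathbb G}_m$ of a $4$-dimensional complete intersection in ${\mathbb A}^6$ with the line $x_0=\dots=x_4=0$ removed. The depth along this line is $3$. Hence $\HH^1(Y^\circ,\OO)=0$, and all sections of $\OO(k)$ on $Y^\circ$ are polynomials. By the Euler sequence, $\xi$ is represented by a vector field
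$$\xi=\sum l_i\,\partial_{x_i}+(\gamma\eta+G')\,\partial_\eta,$$
with $l_i$ linear, $\gamma$ constant and $G'$ cubic. The condition that $\xi$ lift $v$ is
\begin{align*}
\xi(G_0)+\dot G-\dot t\eta&=\gamma_1G_0,\\
\xi(\eta Q_0+F_0)+\eta\dot Q+\dot F&=\gamma_2(\eta Q_0+F_0)+Q'G_0
\end{align*}
for some constants $\gamma_1,\gamma_2$ and some quadric $Q'$.

These identities express $v$ linearly in terms of $(\xi,\gamma_1,\gamma_2,Q')$, which ranges over a space of dimension $61+2+15=78$. Two independent choices give $v=0$: the Euler field with $(\gamma_1,\gamma_2,Q')=(3,5,0)$, and $G_0\partial_\eta$ with $(0,0,Q_0)$. So $\dim T^0\le76=177-101$.
\end{proof}

\begin{lemma}\label{amplify}
Let $D$ and $R_1$ be rigid curves meeting at $y\in U$ with $h_{D,R_1}(v)\ne0$, and let $\phi$ be a nonzero linear form on $T_yY_1$. Let $R_2,R_3$ be test curves through $y$ with general tangent directions. Then for some pair $i<j$, Lemma \ref{two} applies to $D,R_i,R_j$ and $\phi\big(h_j(v)\tau_i+h_i(v)\tau_j\big)\ne0$.
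\end{lemma}

\begin{proof}
Lemma \ref{two} applies to all three pairs. Put $\phi_i=\phi(\tau_i)$ and $m_{ij}=h_j(v)\phi_i+h_i(v)\phi_j$. Then $\phi_3m_{12}+\phi_2m_{13}-\phi_1m_{23}=2h_1(v)\phi_2\phi_3\ne0$.
\end{proof}

\begin{proposition}\label{rank}
Let $C$ be a smooth projective curve and $V\subset\HH^0(\omega_C^{2})=\HH^1(T_C)^\vee$ a subspace of dimension at most $101$. There is a flexible, rigid decorated embedding $C\subset Y_1$ satisfying \eqref{planes} for which the map $\bar\kappa:T\to V^\vee$ induced by $\kappa_C$ is surjective. We may prescribe its weight and its degree modulo $3$, and require that it have at least four ends.
\end{proposition}

\begin{proof}
Among the flexible rigid decorated embeddings of $C$, take a general one for which $\bar\kappa$ has the largest rank. Suppose that $\bar\kappa$ is not surjective. Then some nonzero $\alpha\in V$ annihilates its image. The rank is less than $101$, so by Proposition \ref{visible} there are $v\in\ker\bar\kappa$ and test curves $R',R''$, meeting at a point $y_2$, with $h_{R',R''}(v)\ne0$. We will transport this inequality to $C$.

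Choose $y\in C\cap U$ with $\alpha(y)\neq0$. The test curves through $y$ sweep out a dense subset of $Y_1$. Also $R'$ may be replaced by a general deformation, since the free curve $R''$ can follow it and $h_{R',R''}(v)\ne0$ is an open condition. We may therefore assume that a test curve $R$ meets $C$ at $y$ and meets $R'$ at a point $y_1\in U\setminus\{y,y_2\}$, with distinct tangents in both cases.

As $R'$ is rigid, $\NN^u_{R'}\cong\OO(-1)^2$, so $\NN^u_{R'}(y_2)$ is trivial. Hence the linear form
$$\phi(\tau)=\Omega\big(\tau_R,\tau_{R'},\Gamma_{y_2}(\tau)(y_1)\big)$$
is nonzero. By Lemma \ref{amplify} and \eqref{perturb}, we can attach two curves to $R'$ near $y_2$ to obtain a rigid tree $\tilde R'$ with $h_{R,\tilde R'}(v)\ne0$. The same argument, applied to $R$ and $\tilde R'$ at $y_1$, gives a rigid tree $\tilde R\supset R$ with $h_{C,\tilde R}(v)\ne0$.

Now let $\phi(\tau)$ be the pairing of $\alpha$ with the Kodaira-Spencer class of the motion $\Gamma_y(\tau)$ of $C$. For $\tau=\tau_C$ this class is the Schiffer variation, represented by the cocycle $z^{-1}\partial_z$ up to sign. So $\phi\ne0$, because $\alpha(y)\ne0$. Apply Lemma \ref{amplify} once more, to $C$ and $\tilde R$. By Remark \ref{contract} and \eqref{perturb}, we get rigid curves $D_\delta\supset C$ with
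$$\bar\kappa_{D_\delta}=\bar\kappa+\delta\kappa_1+O(\delta^2),\qquad\langle\alpha,\kappa_1(v)\rangle\ne0 .$$
Thus $\kappa_1$ induces a nonzero map from the kernel of $\bar\kappa$ to its cokernel, and the rank increases for small $\delta\ne0$. By (F2), this contradicts maximality.

Finally, by Lemmas \ref{lines} and \ref{two} and (F2), we can attach two lines with arbitrary numbers $\nu_q$ and smooth the union, while preserving rigidity and surjectivity. This adds four ends, raises the degree by $2$, and changes the weight by any desired amount. We do it once, twice or three times, and then use (F1).
\end{proof}

\subsection{Existence of rigid curves with prescribed moduli}\label{final}

We will use Cassels' embedding theorem \cite{Ca76}: given finitely many nonzero elements of a finitely generated field of characteristic $0$, there are infinitely many primes $p$ for which the field embeds in $\QQ_p$ so that these elements become units of $\ZZ_p$.

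\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: choices over $\CC$.} Let $k\le101$ be the codimension of $Z$. Choose an affine \'etale chart $M\to{\mathcal M}_g$ and a smooth map $\varphi:M\to{\mathbb A}^k$ such that $\tilde Z=\varphi^{-1}(0)$ is irreducible and is the reduced preimage of $Z$. Choose a nonzero regular function $\Psi$ on $\cP\times\tilde Z$ such that, where $\Psi\ne0$, we have $t\ne0$, the quintic $GQ+tF=0$ is smooth, and the open condition of the theorem holds. Let $\Psi_r$ be the lowest nonzero homogeneous term of $\Psi$ in $\pi-\pi_0$, of degree $r$. Fix $v_0\in T$ and $[C]\in\tilde Z$ with $\Psi_r(v_0,[C])\ne0$.

Apply Proposition \ref{rank} to $C$ and the conormal space of $\tilde Z$. For each resulting embedding, let the number $\nu_q$ vary at one end. Then $d\varphi\circ\kappa_C$ becomes a matrix $J(\theta)$, polynomial in the weight $\theta$. As the embedding ranges over those with a given degree modulo $3$, the $k\times k$ minors of these matrices have no common zero. So finitely many of them generate the unit ideal of $\CC[\theta]$. We fix such a finite list of embeddings for each of the three residues.

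For each embedding in the lists, take an affine \'etale neighborhood ${\mathcal H}$ in the Hilbert scheme of $Y_1$. We may assume that the curves in ${\mathcal H}$ are smooth and rigid, satisfy \eqref{planes}, and have ordered ends $q_1,\dots,q_n\in S^\circ$, and that their moduli are given by a map $\mu:{\mathcal H}\to M$ sending our embedding to $[C]$. We may also assume that $\mu$ is smooth, by flexibility, and that
$$(u(q_1),\dots,u(q_n)):{\mathcal H}\longrightarrow{\mathbb A}^n$$
is \'etale, by rigidity. The matrix $d\varphi\circ\kappa$ is a regular function of the curve in ${\mathcal H}$ and of its decorations, which are now arbitrary vectors of $\cA$ with $u(a_i)=u(q_i)$.

\smallskip
\emph{Step 2: the prime.} The data of Step 1, the surface $\Sigma$ with the point $o$, the map \eqref{standard} and the family of \S\ref{family} are of finite type and independent of $d$. They are defined, with all the stated smoothness and incidence properties, over a finitely generated subring $\Lambda_0\subset\CC$. We may assume that $\Psi_r(v_0,[C])$ is a unit of $\Lambda_0$ and that the minors generate the unit ideal of $\Lambda_0[\theta]$. By Cassels' theorem, fix an embedding $\Lambda_0\subset\ZZ_p$ with $p>100$. Fix also an embedding $\QQ_p\subset\CC$ which is the identity on $\Lambda_0$.

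All the sections $P_a$ have good reduction at this one prime. Indeed, the $u_j$ remain distinct and no three have sum zero modulo $p$. So the reduction of $\Sigma$ is an elliptic surface with integral fibers, and it has a section in the class \eqref{class}. Being a $(-1)$-curve, this section is the only effective divisor in its class, hence it is the reduction of $P_a$. It misses $o$, which remains a singular point of a fiber. Thus the description of the caps at the start of \S\ref{caps} is valid over $\ZZ_p$ whenever $(u(a),\lambda)\in S^\circ(\ZZ_p)$.

\smallskip
\emph{Step 3: a degenerate curve of degree $d$.} Given $d$, choose an embedding of $C$ from our lists such that $\deg C\equiv d$ modulo $3$ and $J=J(d)$ has rank $k$ modulo $p$. Let $\nu_1,\dots,\nu_n\in\ZZ_p$ be the corresponding numbers, so that $\deg C+\sum\nu_i=d$. Since $\varphi\circ\mu$ is smooth, there is $C'\in{\mathcal H}(\ZZ_p)$ congruent to $C$ modulo $p$ with
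$$\varphi(\mu(C'))=-pJv_0 .$$
Let $q_i'$ be its ends. Choose integral vectors $a_i\in\cA$ congruent to $a(u(q_i'),\nu_i)$ modulo $p^4$, with last two entries zero and all entries at most $9p^4$ in absolute value. The integer $d-\deg C-\sum\deg a_i$ is divisible by $3p^4$. It is positive once $d$ exceeds a bound depending only on $p$ and our lists. By Lagrange's theorem it then equals $3p^4(m_1^2+\dots+m_4^2)$ with $m_i\in\ZZ$.

For $i\le4$, add $p^2m_i(0,\dots,0,1,-1)$ to $a_i$. This raises $\deg a_i$ by $3p^4m_i^2$, so now
$$\deg C+\sum\deg a_i=d,\qquad a_i\equiv a(u(q_i'),\nu_i)\pmod{p^2}.$$
By \'etaleness, there is $C''\in{\mathcal H}(\ZZ_p)$ congruent to $C'$ modulo $p^2$ whose ends satisfy $u(q_i'')=u(a_i)$. Attach the caps $R_{a_i,\lambda(q_i'')}$ to $C''$. We obtain a nodal curve $D$ over $\ZZ_p$, of arithmetic genus $g$ and degree $d$, in the central fiber of $W$.

\smallskip
\emph{Step 4: moving onto $Z$.} The cohomology computation in Lemma \ref{integral} holds modulo $p$, and $W\to\cP$ is flat along $D$. Hence $D$ has a unique formal deformation in $W$ over $\Lambda=\ZZ_p[[\pi-\pi_0]]$. By Grothendieck's existence theorem, it gives a nodal curve over $\Lambda$ with a map to ${\mathcal X}$. Contracting the rational tails gives a map $\mu_D:\mathrm{Spec}\,\Lambda\to M$ which extends $\mu(C'')$.

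Put $\Phi=\varphi\circ\mu_D\in\Lambda^k$. Its constant term is congruent to $-pJv_0$ modulo $p^2$. By Lemma \ref{integral}, applied over $\CC$, its linear term is the matrix $d\varphi\circ\kappa$ of the decorated curve $(C'',a_i)$. This matrix is congruent to $J$ modulo $p$, because it is a regular function of the decorated curve. Therefore $p^{-1}\Phi(\pi_0+pv)$ is a convergent power series in $v$ over $\ZZ_p$, with reduction $J(v-v_0)$. By Hensel's lemma it has a zero $v\equiv v_0$ modulo $p$.

At $\pi=\pi_0+pv$, we have $\mu_D(\pi)\in\tilde Z$ and $d\Phi$ has rank $k$. Moreover,
$$\Psi(\pi,\mu_D(\pi))\equiv p^r\,\Psi_r(v_0,[C])\not\equiv0\pmod{p^{r+1}}.$$
So $t\ne0$, the quintic $X$ defined by $\pi$ is smooth, and the required open condition holds.

\smallskip
\emph{Step 5: the curve on $X$.} Let $D_\pi\to X$ be the resulting curve over $\QQ_p$. Each node deforms as $zw=t$, so $D_\pi$ is smooth. It is geometrically connected, of genus $g$ and degree $d$, and its moduli point lies in $Z$. The map is unramified and its normal bundle has no sections, since the same is true modulo $p$ for the map to $W$.

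It remains to check injectivity. Modulo $p$, the curve $C''$ is embedded in $W^1$ and each cap is embedded in $W^2$. By \eqref{planes}, the caps lie in distinct planes $\Pi_\lambda$, and they miss the vertex. Using \eqref{planes} again, the images in $\PP^4$ of distinct components meet only at the nodes. Suppose that two geometric points of $D_\pi$ have the same image in $X$. They must then specialize to points on one component. They therefore define two integral points of the same separated scheme $W^i$, which agree generically because $t\ne0$, and so agree. Hence the two points have the same specialization, and they coincide because the map is unramified there.

Extending scalars along $\QQ_p\subset\CC$, we obtain the desired curve on a smooth quintic. Its moduli map is transverse to $Z$ because $d\Phi$ has rank $k$ at $\pi$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHT11}
F. Bogomolov, B. Hassett and Y. Tschinkel, \emph{Constructing rational curves on K3 surfaces}, Duke Math. J. \textbf{157}, 535--550 (2011)

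\bibitem{Ca76}
J. W. S. Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc. \textbf{14}, 193--198 (1976)

\bibitem{CFGK17}
C. Ciliberto, F. Flamini, C. Galati and A. L. Knutsen, \emph{Moduli of nodal curves on K3 surfaces}, Adv. Math. \textbf{309}, 624--654 (2017)

\bibitem{Cl83}
H. Clemens, \emph{Homological equivalence, modulo algebraic equivalence, is not finitely generated}, Publ. Math. IHES \textbf{58}, 19--38 (1983)

\bibitem{GHS03}
T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16}, 57--67 (2003)

\bibitem{Ka86}
S. Katz, \emph{On the finiteness of rational curves on quintic threefolds}, Compos. Math. \textbf{60}, 151--162 (1986)

\bibitem{Ke15}
M. Kemeny, \emph{The moduli of singular curves on K3 surfaces}, J. Math. Pures Appl. \textbf{104}, 882--920 (2015)

\bibitem{Kn12}
A. L. Knutsen, \emph{On isolated smooth curves of low genera in Calabi-Yau complete intersection threefolds}, Trans. Amer. Math. Soc. \textbf{364}, 5243--5264 (2012)

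\bibitem{Ko96}
J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Ergeb. Math. Grenzgeb. (3) \textbf{32}, Springer (1996)

\bibitem{LL12}
J. Li and C. Liedtke, \emph{Rational curves on K3 surfaces}, Invent. Math. \textbf{188}, 713--727 (2012)

\bibitem{MT91}
B. Mazur and J. Tate, \emph{The $p$-adic sigma function}, Duke Math. J. \textbf{62}, 663--688 (1991)

\bibitem{MM83}
S. Mori and S. Mukai, \emph{The uniruledness of the moduli space of curves of genus 11}, Lecture Notes in Math. \textbf{1016}, 334--353 (1983)

\bibitem{Mu88}
S. Mukai, \emph{Curves, K3 surfaces and Fano 3-folds of genus $\le10$}, in Algebraic Geometry and Commutative Algebra in Honor of Masayoshi Nagata, 357--377 (1988)

\bibitem{Ra22}
Z. Ran, \emph{Regular and rigid curves on some Calabi-Yau and general-type complete intersections}, arXiv:2207.01096 (2022)

\bibitem{Sa10}
G. K. Sankaran, \emph{Smooth rationally connected threefolds contain all smooth curves}, arXiv:0710.3290v2 (2010)

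\bibitem{Yu12}
X. Yu, \emph{On smooth and isolated curves in general complete intersection Calabi-Yau threefolds}, arXiv:1208.6282 (2012)

\bibitem{Za18}
A. Zahariuc, \emph{Deformation of quintic threefolds to the chordal variety}, Trans. Amer. Math. Soc. \textbf{370} (2018), arXiv:1511.04043

\end{thebibliography}
\end{document}
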